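\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb{R}}}
\def\scri{{\mathscr{I}}}
\def\Mt{{\widetilde{M}}}
\def\gt{{\widetilde{g}}}
\def\nb{{\overline{\nabla}}}
\def\Ric{{\mathrm{Ric}}}
\def\cN{{\mathcal{N}}}
\def\cU{{\mathcal{U}}}
\def\cC{{\mathcal{C}}}

\begin{document}
\title[Constant mean curvature and null infinity]{Entire spacelike hypersurfaces of constant mean curvature with prescribed cut at null infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In an asymptotically simple spacetime satisfying the strong energy condition, every continuous cut of future null infinity bounds exactly one entire spacelike hypersurface of given constant mean curvature $H>0$, and this hypersurface is complete. If black holes are allowed to form, the same is true for $H$ above a threshold.
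\end{abstract}
\maketitle

\textit{Mathematics Subject Classification (2020):} 53C50, 53C42, 83C30, 35J93.

\section{Introduction}

We consider entire spacelike hypersurfaces of constant mean curvature in asymptotically flat spacetimes, with prescribed boundary at null infinity. Let $(M,g)$ be a smooth, connected, time-oriented Lorentzian manifold of dimension $n+1\geq3$, with connection $\nb$. For a spacelike hypersurface $\Sigma$ with future unit normal $N$, we set
$$A(v,w)=g(\nb_vN,w),\qquad H=\operatorname{tr}A.$$
Thus a future hyperboloid of radius $r$ in Minkowski space has $H=n/r$. We always assume the strong energy condition
\begin{equation}\label{sec}
\Ric(v,v)\geq0\quad\mbox{for every timelike vector }v.
\end{equation}
We say that $M$ has a \emph{future null infinity} $\scri$ if $M$ is the interior of a manifold with boundary $\Mt=M\cup\scri$, with a smooth defining function $x\geq0$ for $\scri$, such that:
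\begin{enumerate}
\item[(I1)] $\gt=x^2g$ extends to a smooth Lorentzian metric on $\Mt$, and the tensor $x\,\Ric$ tends to zero at $\scri$.
\item[(I2)] $\scri$ is null, and future timelike vectors along $\scri$ point out of $\Mt$. Moreover $\scri=\R\times Y$, where $Y$ is a closed manifold and the lines $\R\times\{y\}$ are the future directed generators.
\item[(I3)] $\Mt$ is globally hyperbolic: it is strongly causal, and $J^+(Z)\cap J^-(Z')$ is compact whenever $Z$ and $Z'$ are.
\end{enumerate}
We call $M$ \emph{asymptotically simple} if it has a future and a past null infinity, and every null geodesic has an endpoint on each of them. Nontrivial vacuum examples are constructed in \cite{CD}.

A \emph{cut} is the graph $S\subset\scri$ of a continuous function $Y\to\R$. A smooth achronal spacelike hypersurface $\Sigma\subset M$ is \emph{entire} if $M\subset I^-(\Sigma)\cup\Sigma\cup I^+(\Sigma)$. It \emph{spans} $S$ if it is entire and its closure in $\Mt$ is compact and equal to $\Sigma\cup S$. The problem is to find a hypersurface of given constant mean curvature which spans a given cut.

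In Minkowski space this problem is well understood. Cheng and Yau \cite{CY} proved that entire hypersurfaces of constant mean curvature are complete. Stumbles \cite{St} and Treibergs \cite{Tr} constructed them with given values at infinity, and Bonsante, Seppi and Smillie \cite{BSS} completed their classification.

For curved spacetimes the question goes back to Goddard \cite{Go}. He asked which asymptotically simple spacetimes contain a complete spacelike hypersurface of constant mean curvature, and suggested that they might form a small subclass. Such hypersurfaces are now used as a gauge for the Einstein equations near null infinity \cite{MR}. Bartnik \cite{B1,B2} constructed maximal hypersurfaces going to spatial infinity, and solved the Dirichlet problem in great generality. Andersson and Iriondo \cite{AI} obtained complete hypersurfaces with $H>0$ reaching special cuts, in asymptotically Schwarzschild spacetimes subject to an interior condition. For arbitrary smooth cuts, Tam \cite{Ta} obtained solutions near infinity in the Schwarzschild spacetime. See \cite{LST} for their boundary behaviour, and \cite{Co} for recent work on boosted maximal hypersurfaces in that spacetime. We know of no earlier result for general cuts of a radiating spacetime.

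Our method comes from Bayard's work \cite{Ba} on the scalar curvature equation in Minkowski space, which itself builds on \cite{B1}. There, an entire solution is a limit of solutions of Dirichlet problems. The tilt is estimated by multiplying it by a large power of the gap between the solution and an auxiliary hypersurface that crosses it. At a maximum of this product, one principal curvature is forced to be large, and an algebraic inequality turns this into a gain. We put this argument in a scale invariant form, so that it remains valid all the way to null infinity, with no regularity of the cut.

To state the results, fix a cut $S$, let $d$ be the Lorentzian distance of $M$, and set
$$E=M\setminus I^-(S),\qquad \cN=E\cap J^-(S),\qquad \tau(q)=\sup_{p\in E}d(p,q).$$
The set $\cN$ is the null hypersurface of light rays arriving at $S$, and $\tau$ is the cosmological time \cite{AGH} of the region above it. We also set
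$$K_c=S\cup\{q\in E:\ \tau(q)\leq c\},\qquad \tau_S=\sup\{c\geq0:\ K_c\mbox{ is compact}\}.$$
Note that $K_0=S\cup\cN$. Our first result assumes that this set is compact.

\begin{theorem}\label{th1}
Let $M$ have a future null infinity and satisfy \eqref{sec}. Let $S$ be a cut such that $K_0$ is compact. Then $\tau_S\in(0,+\infty]$, and for every $H>n/\tau_S$ there is exactly one hypersurface of constant mean curvature $H$ which spans $S$. Its induced metric is complete.
\end{theorem}

\begin{remark}
The threshold cannot be improved. Remove from Minkowski space the causal future of the point $(0,\dots,0,c)$, with $c>0$, and let $S$ be the cut of the light cone of the origin. Then $\tau_S=c$. By uniqueness in Minkowski space, a solution has to be the hyperboloid of radius $n/H$. It avoids the removed set only if $H>n/c$.
\end{remark}

Our second result shows that the hypothesis holds in the standard situations. In particular, under \eqref{sec}, it answers Goddard's question: all asymptotically simple spacetimes contain such hypersurfaces.

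\begin{theorem}\label{th2}
Let $M$ have a future null infinity and satisfy \eqref{sec}.
\begin{enumerate}
\item If $M$ is past null geodesically complete, then $K_0$ is compact for every cut.
\item If $M$ is asymptotically simple, then $\tau_S=+\infty$ for every cut $S$. Hence, for every $H>0$, each cut is spanned by exactly one hypersurface of constant mean curvature $H$, and this hypersurface is complete.
\item Let $M$ be asymptotically simple and $H>0$. Let $f:\R\times Y\to\R$ be continuous, with $f(\cdot,y)$ an increasing bijection of $\R$ for each $y$. Then the hypersurfaces $\Sigma_s$ of mean curvature $H$ spanning the graphs $S_s$ of $f(s,\cdot)$ are the level sets of a continuous time function defined on all of $M$.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (1) imposes no completeness to the future, so it applies to gravitational collapse. We assume no symmetry, no smallness, and no uniform control of the interior of $M$. On the other hand, condition \eqref{sec} is essential to the proofs. We do not study the finer regularity of $\Sigma$ at $\scri$ when the cut is smooth.
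\end{remark}

The paper is arranged as follows. Section \ref{s2} shows that the cosmological time can serve as an upper barrier, and Section \ref{s3} treats the approximating Dirichlet problems. In Section \ref{s4} we construct the entire solution, assuming a local gradient estimate, which is proved in Section \ref{s5}. Section \ref{s6} extends this estimate to infinity, and deduces completeness and uniqueness. Theorem \ref{th2} is proved in Section \ref{s7}.

\section{The cosmological time as a barrier}\label{s2}

Causal relations are taken in $\Mt$. A future causal curve which reaches $\scri$ can only continue along a generator. Hence $M$ is globally hyperbolic and $I^-(S)\subset M$. The usual facts of causality theory \cite[Chapter 14]{ON} apply in $\Mt$, as one sees by extending $\gt$ slightly across $\scri$. By (I3), $J^\pm(Z)$ is closed when $Z$ is compact. The distance $d$ is finite, continuous, and realized by geodesics, and $\tau$ is nondecreasing along future causal curves. By \cite{BS}, we may write
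$$M=\R\times\cC,\qquad g=-\beta\,dt^2+g_t,$$
where each slice $\{t\}\times\cC$ is a spacelike Cauchy hypersurface.

Let $z\in\scri$, and take a smooth $\gt$-timelike curve ending at $z$. It has infinite $g$-length and is future inextendible in $M$. Each of its points in $M$ has a neighbourhood of $z$ in its future. Therefore
\begin{equation}\label{limits}
t\to+\infty\mbox{ at }z,\qquad\mbox{and}\qquad \tau\to+\infty\mbox{ at }z\mbox{ if }z\mbox{ is later than }S.
\end{equation}
If $z$ is earlier than $S$, the points of $M$ near $z$ belong to $I^-(S)$, because short timelike curves take them to points of $\scri$ earlier than $S$. In particular, $K_0$ is closed in $\Mt$.

\begin{lemma}\label{causal}
Suppose that $K_0$ is compact.
\begin{enumerate}
\item[(a)] $M\subset I^+(I^-(S))$ and $E\subset J^+(\cN)$.
\item[(b)] For every $c$, the set $E\cap\{t\leq c\}$ is compact. The function $\tau$ is continuous on $M$, the supremum defining it is attained, and $K_c$ is closed in $\Mt$.
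\item[(c)] $\tau_S>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The set $W=M\cap I^+(I^-(S))$ is open, and contains $M\cap J^-(S)$ and $M\cap J^+(\cN)$. A timelike curve going from $I^-(S)$ to $E$ meets $\cN$, so
$$W=M\cap\bigl(J^-(S)\cup J^+(\cN)\bigr)=M\cap\bigl(J^-(S)\cup J^+(K_0)\bigr).$$
Thus $W$ is also closed in $M$, and $W=M$. Both claims follow.

(b) By \eqref{limits}, $Z=\cN\cap\{t\leq c\}$ is compact. By (a), $E\cap\{t\leq c\}$ is a closed subset of the compact set $J^+(Z)\cap\{t\leq c\}$. So $\tau$ is locally the maximum of $d(p,\cdot)$ over a compact set of points $p$, and is continuous. That $K_c$ is closed now follows from the observations preceding the lemma.

(c) Let $O$ be a relatively compact open neighbourhood of $K_0$ in $\Mt$. The compact sets $K_c\cap\partial O$ decrease to the empty set as $c\to0$, so they are empty for small $c$. By (a), each point of $K_c\cap M$ is joined to $\cN$ by a causal curve, and this curve lies in $K_c$. Hence $K_c\subset O$ for small $c$.
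\end{proof}

We recall the second variation formula for the length $L$ of a unit speed timelike geodesic $\gamma:[0,l]\to M$. If $V$ is the variation field and $V_\perp$ its part normal to $\gamma$, then
\begin{equation}\label{synge}
L''=-\int_0^l\Bigl(|V_\perp'|^2-g\bigl(R(V_\perp,\dot\gamma)\dot\gamma,V_\perp\bigr)\Bigr)ds-\Bigl[g(\nb_VV,\dot\gamma)\Bigr]_0^l.
\end{equation}
When an endpoint moves along a geodesic of a spacelike hypersurface, we have $\nb_VV=A(V,V)N$ there. The next lemma is Hawking's classical focusing argument. Its use to compare cosmological time with mean curvature is known from \cite{ABBZ,BSS}.

\begin{lemma}\label{hawking}
Let $\Sigma$ be a spacelike hypersurface with mean curvature at least $H>0$, and let $p\in M$. If the restriction of $d(p,\cdot)$ to $\Sigma$ has a positive maximum $l$ at an interior point, then $l\leq n/H$.
\end{lemma}

\begin{proof}
A maximizing geodesic $\gamma$ from $p$ to that point is normal to $\Sigma$. Let $E_1,\dots,E_n$ be parallel orthonormal fields normal to $\gamma$. Summing \eqref{synge} over the fields $sE_i$ and using \eqref{sec}, we get $0\geq-nl+Hl^2$.
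\end{proof}

\begin{lemma}\label{height}
Let $\Sigma$ span $S$ and have constant mean curvature $H>0$. Then $\Sigma\cap J^-(S)=\emptyset$ and $\Sigma\subset K_{n/H}$.
\end{lemma}

\begin{proof}
A future causal curve starting on $\Sigma$ enters $I^+(\Sigma)$ at once. If it reached $S$, the open set $I^+(\Sigma)$ would contain points of $\Sigma$, contrary to achronality. This proves the first claim.

If $p\in M\setminus J^-(S)$, then $J^+(p)\cap\Sigma=J^+(p)\cap(\Sigma\cup S)$ is compact. Lemma \ref{hawking} gives $d(p,\cdot)\leq n/H$ on $\Sigma$. Such points $p$ are dense in $E$, so $\tau\leq n/H$ on $\Sigma$.
\end{proof}

\section{The Dirichlet problem}\label{s3}

We use the following special case of a theorem of Bartnik \cite[Theorem 4.1]{B2}. The singular set allowed in the general statement consists of null geodesics joining two boundary points. It is empty here, because the boundary is acausal.

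\begin{theorem}[Bartnik]\label{bartnik}
Let $\R\times\cC$ be a globally hyperbolic spacetime, split as in Section \ref{s2}. Let $V$ be a smooth compact domain in a slice, whose domain of dependence $D(V)$ has compact closure, and let $F$ be a smooth function on the spacetime. Then there is a continuous achronal graph over $V$, contained in $\overline{D(V)}$, with boundary $\partial V$, whose interior is smooth and spacelike and has mean curvature $F$.
\end{theorem}

In our situation $D(V)$ may run into a singularity. We get around this by modifying the metric and the prescribed curvature in the far future. In this section and the next, $K_0$ is compact and $H>n/\tau_S$.

For a large integer $j\geq H/n$, Lemma \ref{causal}(b) allows us to choose a smooth compact domain $V_j\subset\{t=j\}\cap\{\tau>0\}$ whose interior contains $\{t=j\}\cap\{\tau\geq1/j\}$.

\begin{proposition}\label{dirichlet}
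There is a continuous achronal graph $\Sigma_j\subset K_{n/H}$ over $V_j$, with boundary $\partial V_j$, which is smooth and spacelike in its interior and has mean curvature $H$ on $\{t<j\}$.
\end{proposition}

\begin{proof}
Each point of $I^-(S)$ lies on an inextendible timelike curve of $M$ which stays in $I^-(S)$, and so misses $V_j$. Hence $\overline{D(V_j)}\subset E$, and $\overline{D(V_j)}\cap\{t\leq j+2\}$ is compact. Choose a compact connected domain $W\subset\cC$ which contains the projection of this set, and also a point $y_0$ with $(j,y_0)\notin V_j$.

Let $g'=g-\chi\,dt^2$, where $\chi\geq0$ is smooth with compact support in $\{t>j+1\}$. The slices remain Cauchy hypersurfaces for $g'$. We take $\chi$ so large on $[j+\frac32,j+2]\times W$ that every point of $\{j+2\}\times W$ is in the $g'$-future of $(j+\frac32,y_0)$. The vertical line through this last point misses $V_j$. So the $g'$-domain of dependence $D'\subset D(V_j)$ of $V_j$ does not meet $\{t=j+2\}$. It therefore lies in $\{t<j+2\}$ and has compact closure.

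Choose a smooth function $F\geq H$ which equals $H$ on $\{t\leq j\}$, and which exceeds the $g'$-mean curvature of the slices on $\overline{D'}\cap\{t\geq j+\frac12\}$. Let $\Sigma_j$ be given by Theorem \ref{bartnik} for $g'$ and $F$. At an interior maximum of $t$ on $\Sigma_j$, the value of $F$ is at most the mean curvature of the slice. Hence $\Sigma_j\subset\{t<j+\frac12\}$, where $g'=g$.

Finally, $\tau<1/j\leq n/H$ on $\partial V_j$. Suppose that the maximum of $\tau$ on $\Sigma_j$ is positive and is attained at an interior point $q$. Choose $p\in E$ with $d(p,q)=\tau(q)$. Then $d(p,\cdot)$ is also maximal at $q$, and Lemma \ref{hawking} gives $\tau(q)\leq n/H$. Thus $\Sigma_j\subset K_{n/H}$.
\end{proof}

\section{The construction of an entire solution}\label{s4}

We need the following estimate, which is proved in Section \ref{s5}.

\begin{proposition}\label{local}
Let $Z\subset M$ be compact, $c\in\R$ and $H>0$. There is a constant $C$ with the following property. Let $\Sigma$ be a spacelike hypersurface such that $\Sigma\cap\{t\leq c\}$ is a compact subset of $Z$, contains no boundary point of $\Sigma$, and has mean curvature $H$. Then $N(t)\leq C$ on $\Sigma\cap\{t\leq c-1\}$.
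\end{proposition}

We call \emph{crossing segment} a compact future timelike curve in $M$ which starts in $I^-(S)$ and ends in $\{\tau>n/H\}$.

\begin{lemma}\label{limit}
Let $(\Sigma_j)$ be a sequence of achronal spacelike hypersurfaces. Assume that:
\begin{enumerate}
\item[(i)] for each $c$ there is a compact set $Z$ for which $\Sigma_j$ satisfies the hypotheses of Proposition \ref{local} when $j$ is large;
\item[(ii)] every accumulation point of the $\Sigma_j$ in $M$ belongs to $K_{n/H}$;
\item[(iii)] each crossing segment meets $\Sigma_j$ when $j$ is large.
\end{enumerate}
Then a subsequence converges smoothly on compact sets to a hypersurface of constant mean curvature $H$ which spans $S$.
\end{lemma}

\begin{proof}
The $\Sigma_j$ are graphs over subsets of $\cC$. By Proposition \ref{local}, they are uniformly spacelike on compact sets, so the mean curvature equation is locally uniformly elliptic. The interior H\"older gradient estimate and the Schauder estimates \cite[Chapters 13 and 6]{GT} bound all derivatives locally. A subsequence thus converges to an achronal spacelike hypersurface $\Sigma$ of mean curvature $H$, closed in $M$. It lies in $K_{n/H}$ and meets every crossing segment.

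Since $K_{n/H}$ is compact and meets $\scri$ along $S$, the closure of $\Sigma$ is compact and contained in $\Sigma\cup S$. Let $z\in S$. Any neighbourhood of $z$ contains a timelike curve going from a point of $I^-(z)$ to a point slightly later than $z$ on its generator. By \eqref{limits}, this curve contains a crossing segment. So $z$ is in the closure of $\Sigma$.

It remains to see that $\Sigma$ is entire. We have $I^-(S)\subset I^-(\Sigma)$, because $S$ is in the closure of $\Sigma$. Let $q\in E$. By Lemma \ref{causal}(a), there is a timelike curve from $I^-(S)$ to $q$. Continue it to the future as far as possible in $M$. Either it ends on $\scri$, necessarily later than $S$, or it leaves the compact set $K_{n/H}$. In both cases it enters $\{\tau>n/H\}$. So $q$ lies on a crossing segment, and $q\in I^-(\Sigma)\cup\Sigma\cup I^+(\Sigma)$.
\end{proof}

\begin{proof}[Proof of existence in Theorem \ref{th1}]
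The hypersurfaces of Proposition \ref{dirichlet} satisfy (ii), and they satisfy (i) with $Z=E\cap\{t\leq c\}$. To check (iii), extend a crossing segment to an inextendible timelike curve $\gamma$ of $M$. For large $j$, this curve passes through $\{t=j\}$ at a point where $\tau>n/H$, hence at a point of $V_j$.

The set $\Sigma_j\cup(\{t=j\}\setminus V_j)$ is the graph of a bounded continuous function on $\cC$. So $\gamma$ meets this set, and therefore meets $\Sigma_j$. Before the segment $\gamma$ lies in $I^-(S)$, and after it $\tau>n/H$. The intersection point is thus on the segment, and Lemma \ref{limit} applies.
\end{proof}

\section{The uniform gradient estimate}\label{s5}

Let $h$ be a smooth function on an open subset of $M$, which has timelike gradient and increases to the future. We set
$$\alpha^2=-g(\nb h,\nb h),\qquad T=-\nb h/\alpha,$$
with $\alpha>0$, and we denote by $\|\cdot\|$ the norms defined by the Riemannian metric $g+2\,g(T,\cdot)\otimes g(T,\cdot)$. On a spacelike hypersurface $\Sigma$ we set
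$$\nu=-g(N,T)\geq1,\qquad P=N(h)=\alpha\nu.$$
The vector $N$ and all unit vectors tangent to $\Sigma$ have $\|\cdot\|$-norm at most $\sqrt2\,\nu$. We write $\nabla$ and $\Delta$ for the connection and Laplacian of $\Sigma$. Finally, we write
$$\nb^2h=-\lambda g+B,$$
where the constant $\lambda$ is $0$ or $1$.

The following lemma is the scale invariant form of the argument of \cite[Section 4]{Ba}. The case $\lambda=0$ recovers an interior estimate of Bartnik \cite{B1,B2}. The case $\lambda=1$ is modelled on the estimate of Cheng and Yau \cite{CY}, and will be used at infinity.

\begin{lemma}\label{key}
There are $\varepsilon\in(0,1)$ and $C_0>0$, depending only on $n$, with the following property. Let $\Sigma$ have constant mean curvature $H>0$, and let $G$ be a smooth function of one variable with $b=-G'>0$. Suppose that $Pe^{G(h)}$ has a local maximum at an interior point where
\begin{equation}\label{small}
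\begin{gathered}
\|B\|\leq\varepsilon b\alpha^2,\qquad\|\nb B\|\leq\varepsilon b^2\alpha^3,\qquad\|\Ric\|\leq\varepsilon b^2\alpha^2,\\
G''\geq-\varepsilon b^2,\qquad\lambda\leq b\alpha^2.
\end{gathered}
\end{equation}
Then, at this point, either $P\leq2\alpha$ or $bP\leq C_0H$.
\end{lemma}

\begin{proof}
Let $(e_i)$ be an orthonormal frame of $\Sigma$, and sum over repeated indices. We have $|\nabla h|^2=P^2-\alpha^2$, and
\begin{align}
\nabla_{ij}h&=PA_{ij}-\lambda\delta_{ij}+B_{ij},\label{hess}\\
P_i&=A_{ij}h_j+B(e_i,N).\label{dP}
\end{align}
Since $H$ is constant, the Codazzi equation gives $\operatorname{div}A=\Ric(N,\cdot)$. Differentiating \eqref{dP} and using \eqref{hess}, we obtain
\begin{equation}\label{lapP}
\begin{split}
\Delta P={}&P|A|^2-\lambda H+2A_{ij}B_{ij}+HB(N,N)\\
&+(\nb_{e_i}B)(e_i,N)+\Ric(N,\nabla h).
\end{split}
\end{equation}

We now work at the maximum point, and assume that $\nu>2$. Set
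$$z=bP=b\alpha\nu,\qquad\xi=\nabla h/P,$$
so that $\frac12\leq|\xi|\leq1$. Below, $C$ depends only on $n$. By \eqref{small}, the components of $B$ in the frame $(e_i,N)$ are at most $C\varepsilon zP$. The last two terms of \eqref{lapP} are at most $C\varepsilon z^2P$ in absolute value, and $\lambda\leq zP$. Hence
\begin{equation}\label{two}
\frac{\Delta P}{P}\geq|A|^2-Hz-C\varepsilon z\,(|A|+H+z),\qquad b\,\Delta h\leq Hz+C\varepsilon z^2.
\end{equation}

The first order condition reads $\nabla\log P=z\xi$. With \eqref{dP}, it gives $|A\xi-z\xi|\leq C\varepsilon z$. Choosing $e_1=\xi/|\xi|$, we find $|A_{11}-z|\leq C\varepsilon z$. Since the trace of $A$ is $H$,
\begin{equation}\label{gain}
|A|^2\geq A_{11}^2+\frac{(H-A_{11})^2}{n-1}\geq\Bigl(\frac{n}{n-1}-C\varepsilon\Bigr)z^2-CHz.
\end{equation}

The second order condition is
$$0\geq\frac{\Delta P}{P}-z^2|\xi|^2-b\,\Delta h+G''P^2|\xi|^2.$$
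Using \eqref{two}, the bound $G''P^2\geq-\varepsilon z^2$ and the inequality $z|A|\leq|A|^2+z^2$, we get
$$0\geq(1-C\varepsilon)|A|^2-(1+C\varepsilon)z^2-CHz.$$
By \eqref{gain}, this yields
$$0\geq\Bigl(\frac1{n-1}-C\varepsilon\Bigr)z^2-CHz.$$
For $\varepsilon$ small we conclude that $z\leq C_0H$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
The auxiliary hypersurface is the slice $\{t=c\}$. Take $h=t$, $\lambda=0$ and $G=k\log(c-t)$. Then $b=k/(c-t)$ and $G''=-b^2/k$. If $k$ is large in terms of $Z$ and $c$, the conditions \eqref{small} hold on all of $Z\cap\{t<c\}$.

If $\Sigma\cap\{t<c\}$ is not empty, the function $(c-t)^kP$ attains a positive maximum on it. At the maximum, Lemma \ref{key} bounds $P$ in terms of $Z$, $c$ and $H$. Hence $(c-t)^kP\leq C$ on $\Sigma\cap\{t\leq c\}$, and the proposition follows.
\end{proof}

\section{The gradient estimate at infinity and uniqueness}\label{s6}

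Throughout this section, $K_0$ is compact and $H>n/\tau_S$.

\subsection{The auxiliary function}
We construct a function which behaves near $S$ like half the squared distance to a point of Minkowski space. The rescaling used below is Penrose's plane wave limit \cite{Pe}, taken along a generator of $\scri$.

\begin{lemma}\label{rho}
There are a neighbourhood $O$ of $S$ in $\Mt$ and a smooth function $\rho$ on $\overline O\cap M$, comparable to $1/x$, which has timelike gradient and increases to the future. With the notation of Section \ref{s5} for $h=\rho$ and $\lambda=1$, it satisfies
\begin{equation}\label{asym}
\frac{\alpha^2}{\rho}\to2,\qquad\|B\|\to0,\qquad\rho^{1/2}\|\nb B\|\to0,\qquad\rho\,\|R\|\to0
\end{equation}
uniformly as $x\to0$.
\end{lemma}

\begin{proof}
We first pass to the usual Bondi gauge. The vector field $\zeta=\widetilde\nabla x$ is tangent to the generators of $\scri$ and future directed there, and $\gt(\zeta,\zeta)=x\phi$ with $\phi$ smooth. Replacing $x$ by $\omega x$ changes $\phi$ on $\scri$ into $\omega^{-1}(\phi+2\zeta(\log\omega))$. Solving an ordinary differential equation along the generators, we may assume that $\phi=0$ on $\scri$. Now
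$$x\,\Ric=x\,\widetilde{\Ric}+(n-1)\widetilde\nabla^2x+(\widetilde\Box x-n\phi)\,\gt.$$
By (I1) the right hand side vanishes on $\scri$. Taking the trace gives $\widetilde\Box x=0$, and then $\widetilde\nabla^2x=0$, on $\scri$. So the degenerate metric of $\scri$ is invariant along the generators, and comes from a Riemannian metric $\sigma$ on $Y$.

Choose a smooth function $u$ on $\scri$ with $\zeta(u)=1$ and $u>1$ on $S$. Extend $u$ and the projection $y:\scri\to Y$ to a collar. In the coordinates $(u,x,y^a)$,
$$\gt^{xx}=O(x^2),\quad\gt^{xu}=1+O(x),\quad\gt^{xa}=O(x),\quad\gt^{ab}=\sigma^{ab}(y)+O(x),$$
and all components are smooth. Let $O$ be a small relatively compact neighbourhood of $S$ on which $u>1$, and set $\rho=u/x$.

Given a point $(u_0,\mu,y_0)$ of $\overline O\cap M$, introduce coordinates by $x=\mu\hat x$ and $y=y_0+\sqrt\mu\,\hat y$, keeping $u$ unchanged. The expansions above show that, as $\mu\to0$, the metric $\mu g$ converges smoothly near $(u_0,1,0)$, uniformly in $(u_0,y_0)$, to
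$$\hat g=\hat x^{-2}\bigl(2\,du\,d\hat x+|d\hat y|^2\bigr).$$
Here the norm is that of $\sigma(y_0)$. Setting $r=1/\hat x$, $X=r\hat y$ and $v=u+\frac12r|\hat y|^2$, we find $\hat g=-2\,dv\,dr+|dX|^2$. So $\hat g$ is flat. Moreover,
$$\mu\rho=ur=vr-\tfrac12|X|^2$$
is half the squared Lorentzian distance from the origin. Its Hessian for $\hat g$ is $-\hat g$, and its gradient has squared norm $-2\mu\rho$. Scaling back, and noting that $\mu$ is comparable to $1/\rho$, we obtain \eqref{asym}. We shrink $O$ so that the gradient of $\rho$ is timelike everywhere.
\end{proof}

Fix $\rho_0\geq1$, larger than the maximum of $\rho$ on $K_{n/H}\cap\partial O$, and set
$$\cU=K_{n/H}\cap M\cap O\cap\{\rho\geq\rho_0\}.$$
The set $(K_{n/H}\cap M)\setminus\cU$ is relatively compact in $M$, and $\rho$ is proper on $\cU$. A future causal curve in $K_{n/H}\cap M$ which starts in $\cU$ stays in $\cU$. By \eqref{asym}, we may take $\rho_0$ so large that, on $\cU$,
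\begin{equation}\label{asym2}
\rho\leq\alpha^2\leq3\rho,\qquad\|B\|\leq\frac\varepsilon2,\qquad\|\nb B\|\leq\frac{\varepsilon}{\rho^{1/2}},\qquad\|R\|+\|\Ric\|\leq\frac\varepsilon\rho.
\end{equation}

\subsection{Completeness}

\begin{proposition}\label{global}
Let $\Sigma$ span $S$ and have constant mean curvature $H$. Then $N(\rho)\leq C\rho$ on $\Sigma\cap\cU$. Moreover, $\Sigma$ carries a smooth proper function $\psi\geq0$ such that $|\nabla\psi|\leq C$ and $\Delta\psi\leq C$. In particular, $\Sigma$ is complete.
\end{proposition}

\begin{proof}
By Lemma \ref{height}, $\Sigma\subset K_{n/H}$. For $\Lambda>\rho_0$, we use the auxiliary hypersurface $\{\rho=\Lambda\}$. Take $h=\rho$, $\lambda=1$, $k=1/\varepsilon$, and
$$G=-\log\rho+k\log(1-\rho/\Lambda).$$
Then
$$b=\frac1\rho+\frac k{\Lambda-\rho}\geq\frac1\rho,\qquad G''\geq-\frac k{(\Lambda-\rho)^2}\geq-\varepsilon b^2.$$
Together with \eqref{asym2}, this gives \eqref{small} on $\cU\cap\{\rho<\Lambda\}$.

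The function $(1-\rho/\Lambda)^kP/\rho$ attains its maximum on the compact set $\Sigma\cap\cU\cap\{\rho\leq\Lambda\}$. If this happens where $\rho>\rho_0$, Lemma \ref{key} gives $P/\rho\leq\max(2\sqrt3,C_0H)$ there. Otherwise it happens on the compact set $\Sigma\cap\{\rho=\rho_0\}$. In both cases the maximum is bounded independently of $\Lambda$. Letting $\Lambda\to+\infty$, we obtain $P\leq C\rho$.

It follows that $|\nabla\log\rho|\leq C$ and $\nu^2\leq C\rho$ on $\Sigma\cap\cU$. By \eqref{hess},
$$\Delta\log\rho\leq\frac{HP+C\nu^2}{\rho}\leq C.$$
Any smooth function $\psi\geq0$ equal to $\log\rho$ outside a compact subset of $\Sigma$ has the required properties.
\end{proof}

\subsection{Uniqueness}
In Minkowski space, uniqueness is proved in \cite{BSS} by applying the Omori--Yau principle to the distance between two solutions. We follow that idea. Proposition \ref{global} supplies both the penalizing function and the curvature bound needed in a curved spacetime.

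\begin{proposition}\label{compare}
Let $\Sigma_1$ span $S$, and let $\Sigma_2$ span a cut contained in $J^-(S)$. If both have constant mean curvature $H$, then $\Sigma_2\cap I^+(\Sigma_1)=\emptyset$.
\end{proposition}

\begin{proof}
If $Z\subset M\setminus J^-(S)$ is compact, then so is $J^+(Z)\cap\Sigma_2$. As in Lemma \ref{height}, it follows that $\tau\leq n/H$ on $\Sigma_2$. Suppose for contradiction that
$$m=\sup\{d(p,q):\ p\in\Sigma_1,\ q\in\Sigma_2\}>0.$$
We have $m\leq n/H$. Let $\psi$ be the function on $\Sigma_1$ given by Proposition \ref{global}. For small $\delta>0$, the function $d(p,q)-\delta\psi(p)$ attains its maximum on $\Sigma_1\times\Sigma_2$, at a pair $(p,q)$ with $l=d(p,q)\geq m/2$. Below, constants do not depend on $\delta$.

Let $\gamma:[0,l]\to M$ be a maximizing unit speed geodesic from $p$ to $q$. It lies in $K_{n/H}$. By the first variation formula, $\gamma$ is normal to $\Sigma_2$, and the part of $\dot\gamma(0)$ tangent to $\Sigma_1$ is $\delta\nabla\psi$. So there is an orthonormal basis $(e_i)$ of $T_p\Sigma_1$ such that
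$$\dot\gamma(0)=\cosh\theta\,N+\sinh\theta\,e_1,\qquad0\leq\theta\leq C\delta.$$

\emph{Step 1: the curvature along $\gamma$.} We claim that, for some $s_0\in(0,m/2]$ independent of $\delta$,
\begin{equation}\label{tidal}
|g(R(e,\dot\gamma)\dot\gamma,e)|\leq C\quad\mbox{on }[0,s_0],\mbox{ for every unit vector }e\perp\dot\gamma.
\end{equation}
If $p\notin\cU$, the initial velocity stays in a compact subset of $TM$, and the claim is clear. If $p\in\cU$, then $\gamma$ stays in $\cU$. Set $w=(\log\rho\circ\gamma)'>0$. By Proposition \ref{global}, $w(0)\leq e^\theta N(\rho)/\rho\leq C$. The tilt $\nu_\gamma=-g(\dot\gamma,T)=\rho w/\alpha$ satisfies $\nu_\gamma^2\leq\rho w^2$. Hence, by \eqref{asym2},
$$w'=\frac{1+B(\dot\gamma,\dot\gamma)}{\rho}-w^2\leq\frac{1+\nu_\gamma^2}{\rho}-w^2\leq1.$$
So $w\leq C$ and $\nu_\gamma^2\leq C\rho$ along $\gamma$.

Decompose $e$ into its component in the plane spanned by $\dot\gamma$ and $T$ and its component orthogonal to that plane. The first contributes at most $C$ to $\|e\wedge\dot\gamma\|$, and the second at most $C\nu_\gamma$. The left hand side of \eqref{tidal} is therefore at most $C\|R\|\nu_\gamma^2\leq C$.

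\emph{Step 2: the second variation.} Let $E_1,\dots,E_n$ be the parallel orthonormal fields normal to $\gamma$ with
$$E_1(0)=\sinh\theta\,N+\cosh\theta\,e_1,\qquad E_i(0)=e_i\quad(i\geq2).$$
Let $\varphi(s)=1+Hs/n$. Fix a smooth function $\chi$ with $\chi(0)=1$ which vanishes for $s\geq s_0$, and set
$$V_1=\bigl(\varphi+(\cosh\theta-1)\chi\bigr)E_1-\chi\sinh\theta\,\dot\gamma,\qquad V_i=\varphi E_i\quad(i\geq2).$$
Then $V_i(0)=e_i$ and $V_i(l)=\varphi(l)E_i(l)$ for all $i$. Consider variations of $\gamma$ with these fields, whose endpoints move along geodesics of $\Sigma_1$ and $\Sigma_2$. By maximality, the sum of the second variations of length is at most $\delta\Delta\psi\leq C\delta$.

We compute this sum by \eqref{synge}. By \eqref{tidal}, the terms involving $\chi$ contribute at most $C\theta^2$ in absolute value. Using \eqref{sec}, we obtain
\begin{align*}
C\delta&\geq-\int_0^l\bigl(n\varphi'^2-\varphi^2\,\Ric(\dot\gamma,\dot\gamma)\bigr)ds+H\varphi(l)^2-H\cosh\theta-C\theta^2\\
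&\geq\frac{H^2l}{n}-C\delta^2.
\end{align*}
Since $l\geq m/2$, this is impossible for small $\delta$.
\end{proof}

If two hypersurfaces of mean curvature $H$ span $S$, Proposition \ref{compare} shows that neither meets the chronological future of the other. Being entire, they coincide. This completes the proof of Theorem \ref{th1}.

\section{Asymptotically simple spacetimes}\label{s7}

We now prove the three parts of Theorem \ref{th2}.

\subsection{Compactness of $K_0$}
This is the argument of Penrose's singularity theorem. Suppose first that $S$ is smooth. Each point of $\cN$ is joined to $S$ by a null geodesic which is normal to $S$ and transverse to $\scri$. Near $S$, the null geodesics of this kind form a smooth hypersurface transverse to $\scri$.

The $g$-area element of its sections $S'=\{x=\mathrm{const}\}$ is $x^{1-n}$ times a smooth positive density. So, for small $x$, the past directed expansion of $S'$ along these geodesics is negative. By continuity, \eqref{sec} holds also for null vectors. As the geodesics are past complete, each of them contains a focal point of $S'$ within a uniformly bounded affine distance. Beyond it, the geodesic lies in $I^-(S')\subset I^-(S)$ \cite[Chapters 10 and 14]{ON}. Thus the closed set $K_0$ is contained in a compact set.

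If $S$ is only continuous, choose smooth cuts $S_-$ earlier than $S$ and $S_+$ later than $S$. By Lemma \ref{causal}(a) for $S_-$,
$$K_0(S)\subset J^+(K_0(S_-))\cap J^-(S_+),$$
and the right hand side is compact by (I3). This proves (1).

\subsection{Compactness of $K_c$}
Let $M$ be asymptotically simple. Its null geodesics are complete, because affine parameters for $g$ and $\gt$ are related by $ds=x^{-2}d\tilde s$. So $K_0$ is compact.

Suppose that some $K_c$ is not compact. Take points of $K_c$ leaving every compact subset of $\Mt$, and join them to $\cN$ by causal curves in $K_c$. A limit curve $\gamma$ is future inextendible in $\Mt$ and lies in $K_c$. It does not meet $\scri$, for otherwise it would follow a generator beyond $S$.

Let $Q=I^-(\gamma)$. We have $\tau\leq c$ on $Q$, so $Q\neq M$ by \eqref{limits}. Pick $r\in M\cap\partial Q$. Join points of $Q$ tending to $r$, by timelike curves, to points of $\gamma$ leaving every compact set. A limit curve $\gamma'$ starts at $r$, is future inextendible in $\Mt$, and lies in $\overline Q$. Since $r\notin Q$, it does not meet $I^+(r)$, so its part in $M$ is a null geodesic.

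By asymptotic simplicity, $\gamma'$ reaches $\scri$. It then follows a generator to its end. Hence $\overline Q$ contains a point of $\scri$ later than $S$. This contradicts \eqref{limits}, and proves (2).

\subsection{The foliation}
\emph{The leaves are ordered.} Let $s<s'$. By Proposition \ref{compare}, $\Sigma_s\subset\Sigma_{s'}\cup I^-(\Sigma_{s'})$. The set $\Sigma'=\Sigma_s\cap\Sigma_{s'}$ is compact, since the two cuts are disjoint. By the strong maximum principle it is open in $\Sigma_s$.

Suppose that it is not empty. The set $M\cap(J^-(\Sigma')\cup J^+(\Sigma'))$ is closed in $M$. It is also open, being equal to $M\cap(I^-(\Sigma')\cup\Sigma'\cup I^+(\Sigma'))$. So it is all of $M$, and achronality gives $\Sigma_s=\Sigma'$. This is absurd, as $\Sigma_s$ is not compact. Thus $\Sigma_s\subset I^-(\Sigma_{s'})$.

\emph{The leaves vary continuously.} Let $\tau_s$ be the cosmological time associated with $S_s$. By Lemma \ref{height} and the definition of spanning,
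\begin{equation}\label{sides}
q\in I^-(S_s)\ \Rightarrow\ q\in I^-(\Sigma_s),\qquad\tau_s(q)>n/H\ \Rightarrow\ q\in I^+(\Sigma_s).
\end{equation}
Both hypotheses in \eqref{sides} are open conditions on $(s,q)$. For the second one, choose $p\notin J^-(S_s)$ with $d(p,q)>n/H$, and note that the closed set $J^+(p)$ also misses the nearby cuts.

Therefore, if $s_j\to s$, the sequence $(\Sigma_{s_j})$ satisfies (ii) and (iii) of Lemma \ref{limit} for the cut $S_s$. It satisfies (i) with $Z=\{t\leq c\}\setminus I^-(S_{s-1})$. By that lemma and uniqueness, $\Sigma_{s_j}$ converges to $\Sigma_s$.

\emph{The leaves cover $M$.} Let $q\in M$. By the continuity just proved, the disjoint sets
$$\{s:\ q\in I^-(\Sigma_s)\}\qquad\mbox{and}\qquad\{s:\ q\in I^+(\Sigma_s)\}$$
are open. The first is not empty, because $q\in I^-(S_s)$ for large $s$.

For the second, note that $q$ is joined to past null infinity by a timelike curve of infinite length. So there is $p\in M$ with $d(p,q)>n/H$. The set $J^+(p)\cap J^-(S_0)$ is compact, hence $p\notin J^-(S_s)$ when $s$ is negative enough. For such $s$ we have $\tau_s(q)>n/H$, and $q\in I^+(\Sigma_s)$ by \eqref{sides}.

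Since $\R$ is connected, $q$ lies on a leaf $\Sigma_{s(q)}$, which is unique. The strict sublevel and superlevel sets of $q\mapsto s(q)$ are the open sets $M\cap I^\mp(\Sigma_s)$, so this function is continuous. It increases strictly along future causal curves, because the leaves are spacelike and achronal. This proves (3). \qed

\end{document}
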